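\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Diff}{\mathrm{Diff}_\partial}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vx}{vert}

\begin{document}
\title{Exotic Spheres and their Smooth Triangulations with Few Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57R05, 57R60, 57Q15}
\keywords{smooth triangulation, minimal triangulation, exotic sphere, Gromoll map, manifold like a projective plane}

\begin{abstract}
We show that there is a constant $C$ such that, for infinitely many $d$, some exotic $d$-sphere has a smooth triangulation with at most $d+C$ vertices. For infinitely many $d$ there are also exotic $d$-spheres that need more than $d+\sqrt{d/2}$ vertices. Finally, a closed $d$-manifold that is not homeomorphic to a sphere and has a smooth triangulation with $\frac{3d}{2}+3$ vertices is diffeomorphic to a projective plane.
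\end{abstract}
\maketitle

\section{Introduction}

A \emph{smooth triangulation} of a closed smooth $d$-manifold $M$ is a homeomorphism $t\colon |K|\to M$ from a simplicial complex that restricts to a smooth embedding on every closed simplex. Such triangulations exist, $K$ is always a combinatorial manifold, and its PL type depends only on $M$~\cite{Whitehead40,Munkres}. Write $\vx(M)$ for the least number of vertices in a smooth triangulation of $M$. Then $\vx(M)\geq d+2$, with equality for the standard sphere. The problem of what a small excess $\vx(M)-d$ forces on $M$ goes back to Kuiper's study of the smoothings carried by a fixed triangulation~\cite{Kuiper}.

For the underlying PL manifold, the basic result is due to Brehm and K\"uhnel~\cite{BK87} (see~\cite{Lutz} for a survey). A combinatorial $d$-manifold with $n$ vertices that is not a PL sphere satisfies
\begin{equation}\label{EBK}
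n\geq \tfrac{3d}{2}+3.
\end{equation}
If equality holds, then $d\in\{2,4,8,16\}$ and the manifold is \emph{like a projective plane} in the sense of Eells and Kuiper~\cite{EK}.

This leaves two questions. The first is how many vertices an exotic sphere needs. Exotic spheres of dimension at least $5$ are PL spheres, so~\eqref{EBK} says nothing about them. The lower bounds that we know of, going back to~\cite{Kuiper}, have the form $d+\text{const}$. To our knowledge it has not been decided whether the excess of an exotic sphere must tend to infinity with $d$, as~\eqref{EBK} would suggest, or even whether it can.

We settle both alternatives. Let $p\geq5$ be a prime, let $s\geq1$, and put
$$
d=2(p^2-1)s-2p.
$$
The element $\beta_s$ of the stable $d$-stem is represented by a unique homotopy sphere $E_{p,s}$, which is exotic of order $p$ (see Section~\ref{SBeta}).

\begin{theorem}\label{TMain}
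Let $p\geq 5$ be a prime.
\begin{enumerate}
\item[$(i)$] There is a constant $C_p$ such that $\vx(E_{p,s})\leq \dim E_{p,s}+C_p$ for every $s\geq1$.
\item[$(ii)$] $\vx(E_{p,1})\geq \dim E_{p,1}+p+1$.
\end{enumerate}
\end{theorem}

\begin{example}
Take $p=5$. In every dimension $d\equiv38\pmod{48}$ there is an exotic sphere with a smooth triangulation on at most $d+C_5$ vertices. So the Brehm--K\"uhnel theorem has no analogue for smooth structures, even if $\frac d2+3$ is replaced by a function that tends to infinity arbitrarily slowly.
\end{example}

\begin{example}
Take $s=1$ and let $p$ grow. Then $d=2p^2-2p-2<2p^2$, so $\vx(E_{p,1})>d+\sqrt{d/2}$. Thus the excess of exotic spheres is unbounded.
\end{example}

\begin{remark}
For large $s$ the triangulations in~$(i)$ are joins $\partial\Delta^{q+1}\ast L$, where $L$ depends only on $p$. The complex $L$ is chosen fine enough to approximate one compact family of diffeomorphisms. The remaining dimensions serve only as parameters for this family, and each of them costs a single vertex. That periodic families of exotic spheres can come from diffeomorphisms of a disc of fixed dimension is an idea of Crowley and Schick~\cite{CS}, developed further in~\cite{CSS}. Our proof does not give an explicit value of $C_p$.
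\end{remark}

The second question is which manifolds attain equality in~\eqref{EBK}. In dimensions $8$ and $16$ there are infinitely many smooth manifolds like a projective plane, no two of them homeomorphic~\cite{EK,KS}. Brehm and K\"uhnel~\cite{BK92} found $8$-dimensional examples with $15$ vertices, and Gorodkov~\cite{Gorodkov} identified them with $\mathbb HP^2$ by a computer calculation of the first Pontryagin class. The further examples in~\cite{Gaifullin15} were identified in the same way. Gaifullin~\cite{Gaifullin27} found $16$-dimensional examples with $27$ vertices and conjectured that they are $\mathbb OP^2$. For smooth triangulations we show that the nonstandard manifolds never occur.

\begin{theorem}\label{TPlanes}
Let $M$ be a closed connected smooth $d$-manifold, $d\geq1$, that is not homeomorphic to a sphere. If $\vx(M)\leq\frac{3d}{2}+3$, then $M$ is diffeomorphic to $\R P^2$, $\mathbb CP^2$, $\mathbb HP^2$ or $\mathbb OP^2$.
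\end{theorem}

\begin{remark}
Theorem~\ref{TPlanes} does not settle the same question for arbitrary combinatorial manifolds, since these need not be smooth triangulations~\cite{Cairns}. It shows that Gaifullin's conjecture holds for any of his complexes that smoothly triangulates some manifold. We do not know whether they do.
\end{remark}

\section{Some Background}

\subsection{Conventions}

A map on a closed simplex or polyhedral cone is \emph{smooth} at a point if it extends smoothly to a neighbourhood of that point in the affine span. The symbol $\Sigma$ denotes reduced suspension, and $\pi_d^{st}$ is the stable $d$-stem. The group of oriented homotopy $d$-spheres is $\Theta_d$. Inversion in $\Theta_d$ only reverses orientation, so signs in $\Theta_d$ will not matter.

\subsection{Homotopy Spheres}\label{SSpheres}

For $d\geq5$, smoothing theory identifies $\Theta_d$ with $\pi_d(PL/O)$, where $PL/O$ is the homotopy colimit of the spaces $PL_k/O_k$~\cite{HM}. There is a fibration
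$$
PL/O\longrightarrow G/O\longrightarrow G/PL,
$$
and $G/PL[\frac12]\simeq BO[\frac12]$ by a theorem of Sullivan~\cite[Chapter~4]{MM}.

Suppose that $d\equiv2\pmod4$. Then $\pi_d(O)=0$, so an oriented homotopy $d$-sphere has a unique stable framing, and $\pi_d^{st}=\pi_d(G)$ injects into $\pi_d(G/O)$. Taking the framed bordism class gives an injection $\Theta_d\to\pi_d^{st}$ whose image has index at most $2$~\cite{KM}. Its composite with $\pi_d^{st}\to\pi_d(G/O)$ is, up to sign, the homomorphism induced by $PL/O\to G/O$.

Let $\Diff(D^k)$ be the group of diffeomorphisms of the disc that are the identity near the boundary. An element of $\pi_q\Diff(D^k)$ is represented by a smooth family $f_y$, $y\in D^q$, that is the identity for $y$ near $\partial D^q$. The diffeomorphism $(y,z)\mapsto(y,f_y(z))$ of $D^q\times D^k$ extends by the identity to $S^{q+k}$, and gluing two discs along it defines the \emph{Gromoll map}
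$$
\gamma\colon\pi_q\Diff(D^k)\longrightarrow\Theta_{q+k+1}.
$$

\begin{proposition}[Morlet; see~\cite{BL} and {\cite[Section~2]{CS}}]\label{PMorlet}
For $k\geq6$ there is a homotopy equivalence $\Diff(D^k)\simeq\Omega^{k+1}(PL_k/O_k)$. Under it, $\gamma$ corresponds up to sign to the stabilization $\pi_{q+k+1}(PL_k/O_k)\to\pi_{q+k+1}(PL/O)$.\qed
\end{proposition}

\subsection{The $\beta$-Family}\label{SBeta}

Fix a prime $p\geq5$ and put $e=2(p^2-1)$. Let $V(1)$ be the cofibre of the Adams self-map of the mod $p$ Moore spectrum. It has cells in dimensions $0$, $1$, $2p-1$ and $2p$, and its integral homology is $p$-torsion. Its complex $K$-theory vanishes, because the Adams map is a $K$-theory isomorphism~\cite{Adams}.

\begin{proposition}[Smith~\cite{Smith}]\label{PSmith}
There is a map $v_2\colon\Sigma^eV(1)\to V(1)$ such that, for each $s\geq1$, the composite
$$
\beta_s\colon S^{se}\longrightarrow\Sigma^{se}V(1)\stackrel{v_2^s}{\longrightarrow}V(1)\longrightarrow S^{2p}
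$$
has order $p$ in $\pi^{st}_{se-2p}$. The outer maps are the inclusion of the bottom cell and the projection to the top cell.\qed
\end{proposition}

Since $se-2p\equiv2\pmod4$ and $\beta_s$ has odd order, it is the class of a unique element of $\Theta_{se-2p}$. This is the sphere $E_{p,s}$. We also need Toda's calculation of the unstable groups up to the stem of $\beta_1$.

\begin{proposition}[Toda, {\cite[Chapter~XIII]{Toda}} and~\cite{Toda65}]\label{PToda}
Let $k\geq3$ be odd.
\begin{enumerate}
\item[$(i)$] If $0<j<2p(p-1)-2$ and $j\not\equiv-1,-2\pmod{2p-2}$, then $\pi_{k+j}(S^k)$ is finite of order prime to $p$.
\item[$(ii)$] If $k<2p-1$, then no non-zero multiple of $\beta_1$ desuspends to $S^k$.\qed
\end{enumerate}
\end{proposition}

\subsection{Embedding a Triangulated Manifold}

Let $t\colon|K|\to M$ be a smooth triangulation with $n$ vertices of a closed manifold of positive dimension. We regard $|K|$ as a subcomplex of the boundary of the standard simplex $\Delta$ in the hyperplane $H=\{y\in\R^n\mid y_1+\cdots+y_n=1\}$. The theory of transverse fields of Cairns and Whitehead~\cite{Whitehead61} smooths $|K|$ inside $H\cong\R^{n-1}$. Theorem~\ref{TPlanes} requires an embedding in one dimension less, so we give a direct argument.

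\begin{lemma}\label{LExtend}
The map $t$ extends to a smooth map $\pi\colon U\to M$ on an open neighbourhood $U$ of $|K|$ in $H$.
\end{lemma}

\begin{proof}
Embed $M$ in a Euclidean space. Using a partition of unity and a tubular retraction onto $M$, it suffices to extend each coordinate function $f$ of $t$ near a given point $x\in|K|$. We work with germs at $x$.

Let $\sigma$ be the support of $x$. Choose $i_0\in\sigma$ and use the $y_i$ with $i\neq i_0$ as coordinates on $H$. For a face $\tau\supseteq\sigma$ of $K$, let $r_\tau$ be the projection that sets the coordinates outside $\tau$ to zero, and let $f_\tau$ be a smooth extension of $f|_\tau$ to the affine span of $\tau$.

Start with $F=0$ and run through these faces in order of increasing dimension. At the face $\tau$, replace $F$ by $F+(f_\tau-F)\circ r_\tau$. The new function agrees with $f$ on $\tau$. It is unchanged on each earlier face $\tau'$, because $r_\tau$ maps $\tau'$ into $\tau\cap\tau'$, where $f_\tau-F$ vanishes. The final function is the required extension.
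\end{proof}

\begin{proposition}\label{PEmbed}
If $M$ has a smooth triangulation with $n$ vertices, then $M$ embeds smoothly in $S^{n-2}$.
\end{proposition}

\begin{proof}
Take $\pi$ as in Lemma~\ref{LExtend}. We push $|K|$ along the fibres of $\pi$ until it lies in a smooth convex hypersurface.

For $x\in|K|$, let $C_x$ be the cone of vectors $u$ such that $x+\epsilon u\in|K|$ for all small $\epsilon>0$. A neighbourhood of $t(x)$ is covered by the finitely many smoothly embedded simplices $t(\tau)$ with $x\in\tau$. Their tangent cones therefore cover the tangent space, that is,
\begin{equation}\label{EOnto}
d\pi_x(C_x)=T_{t(x)}M.
\end{equation}
After shrinking $U$ we may thus assume that $\pi$ is a submersion.

Let $\sigma$ be the support of $x$, and let $w$ be the vector from $x$ to the barycentre of $\Delta$. By~\eqref{EOnto} there is a $u\in C_x$ with $d\pi_x(u+w)=0$. For $i\notin\sigma$ we have $u_i\geq0$ and $w_i>0$. Extend $u+w$ to a local section of $\ker d\pi$. At each point $y$ near $x$, its $i$-th coordinate is positive whenever $y_i=0$. This condition is convex. A partition of unity therefore gives, after shrinking $U$, a smooth vector field $W$ on $U$ with
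$$
d\pi(W)=0,\qquad W_i(y)>0\ \text{ whenever }y_i=0.
$$

Consider $h(y)=\sum_i\log y_i$ on $\Int\Delta$. The derivative $dh(W)=\sum_iW_i(y)/y_i$ tends to $+\infty$ as $y$ approaches any point of $|K|$. Shrinking $U$ once more, we have $dh(W)>0$ on $U\cap\Int\Delta$.

Let $\psi_r$ be the flow of $W$. Near a point of $|K|$ with support $\sigma$, the coordinates in $\sigma$ are positive and the others increase strictly along the flow. By compactness there is an $\epsilon>0$ such that $\psi_r(x)\in U\cap\Int\Delta$ for all $x\in|K|$ and $0<r\leq\epsilon$. Choose $c<\min_{x\in|K|}h(\psi_\epsilon(x))$ and put $S=h^{-1}(c)$. The function $h$ is strictly concave and tends to $-\infty$ at $\partial\Delta$. Hence $S$ is a smooth closed convex hypersurface of $H$, diffeomorphic to $S^{n-2}$.

For each $x\in|K|$, the function $r\mapsto h(\psi_r(x))$ increases strictly from $-\infty$. It takes the value $c$ at a unique time $r(x)\in(0,\epsilon)$, which depends continuously on $x$. As $\pi$ is constant along the flow,
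$$
j\colon M\longrightarrow S\cap U,\qquad j(t(x))=\psi_{r(x)}(x),
$$
is a continuous section of $\pi|_{S\cap U}$. This restriction of $\pi$ is a submersion, since $W$ lies in $\ker d\pi$ and is transverse to $S$.

Choose a metric on $M$, a horizontal distribution for $\pi|_{S\cap U}$, and a smooth map $j'\colon M\to S\cap U$ sufficiently close to $j$. For $z\in M$, move $j'(z)$ along the horizontal lift of the short geodesic from $\pi j'(z)$ to $z$. The result is a smooth section of $\pi|_{S\cap U}$, and therefore a smooth embedding of $M$ in $S$.
\end{proof}

\subsection{Straightening a Family of Diffeomorphisms}

Let $X$ be a compact smooth manifold, possibly with boundary, and let $\varphi_x$, $x\in X$, be a smooth family of diffeomorphisms of $S^k$. Extend each of them to a homeomorphism of $\R^{k+1}$ by $\varphi_x(rz)=r\varphi_x(z)$ for $r\geq0$. Fix a $(k+1)$-simplex $B\subset\R^{k+1}$ with the origin in its interior.

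If $L$ is a subdivision of $\partial B$, then the cones on its facets cover $\R^{k+1}$. Let $\Phi_x\colon\R^{k+1}\to\R^{k+1}$ be the map that is linear on each of these cones and agrees with $\varphi_x$ at the vertices of $L$. Put
$$
g_x=\varphi_x^{-1}\circ\Phi_x.
$$

\begin{lemma}\label{LSecant}
Given $\delta>0$, the subdivision $L$ can be chosen so that the following hold for all $x\in X$. The map $\Phi_x$ is injective on each cone. On each cone minus the origin, $g_x(v)$ is smooth in $(x,v)$ and $\|Dg_x-I\|\leq\delta$. Consequently $|g_x(v)-v|\leq\delta|v|$ for all $v$.
\end{lemma}

\begin{proof}
On the facets of $B$, the maps $\varphi_x$ have uniformly bounded first and second derivatives. We use Whitehead's secant approximation~\cite[Section~9]{Munkres}. There are arbitrarily fine subdivisions $L$ whose simplices have thickness bounded below. As their mesh tends to zero, both $\Phi_x-\varphi_x$ and its derivatives along the simplices of $L$ tend to zero on $\partial B$, uniformly in $x$.

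The map $\Phi_x-\varphi_x$ is homogeneous of degree one, so its derivative at $v$ in the direction $v$ is $(\Phi_x-\varphi_x)(v)$, which also tends to zero. Hence $D\Phi_x-D\varphi_x$ tends to zero uniformly on $\partial B$, and by homogeneity on all of $\R^{k+1}-\{0\}$. For fine $L$, each linear piece of $\Phi_x$ is therefore invertible, and $g_x$ is smooth as stated. The estimate for $Dg_x$ follows from
$$
Dg_x(v)=D(\varphi_x^{-1})(\Phi_x(v))\circ D\Phi_x(v)
$$
and the uniform continuity of $D(\varphi_x^{-1})$ on the product of $X$ with a compact neighbourhood of $\partial B$ missing the origin. The last assertion follows by integrating along a ray.
\end{proof}

\section{Proof of Theorem~\ref{TMain}}

We first show that a compact family of diffeomorphisms costs a fixed number of vertices, however many parameters it is made to depend on.

\begin{lemma}\label{LJoin}
Let $X$ be a finite pointed complex and $\varphi\colon X\to\Diff(D^k)$ a pointed map, $k\geq6$. There is a triangulated $k$-sphere $L$ such that, for every $q\geq1$ and every $\alpha\in\pi_q(X)$, the homotopy sphere $\gamma(\varphi_*\alpha)$ is smoothly triangulated by $\partial\Delta^{q+1}\ast L$.
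\end{lemma}

\begin{proof}
Replacing $X$ by a regular neighbourhood in a Euclidean space and changing $\varphi$ by a homotopy, we may assume that $X$ is a compact smooth manifold and that the family $\varphi_x$ is smooth. Regard $D^k$ as a disc in $S^k$ and extend each $\varphi_x$ by the identity. Choose $L$ by Lemma~\ref{LSecant} with $\delta=\frac1{10}$. This choice does not involve $q$ or $\alpha$.

Represent $\alpha$ by a smooth map $S^q\to X$ that sends the complement of a disc $D^q$ to the basepoint. For $0\neq u\in\R^{q+1}$, write $\varphi_u$, $\Phi_u$ and $g_u$ for the maps belonging to $x=\alpha(u/|u|)$.

Let $M$ be the space of rays $[u,v]$ in $\R^{q+1}\times\R^{k+1}$, and consider the homeomorphisms
\begin{align*}
\kappa_1&\colon\{v\neq0\}\longrightarrow\R^{q+1}\times S^k, & \kappa_1[u,v]&=(u,v)/|v|,\\
\kappa_2&\colon\{u\neq0\}\longrightarrow S^q\times\R^{k+1}, & \kappa_2[u,v]&=(u,\varphi_u(v))/|u|.
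\end{align*}
They are smoothly compatible where $u$ and $v$ are both non-zero, so they define a smooth structure on $M$. Cutting along $|u|=|v|$ shows that $M$ is obtained by gluing $D^{q+1}\times S^k$ to $S^q\times D^{k+1}$ by
$$
(y,z)\longmapsto(y,\varphi_{\alpha(y)}(z)).
$$
Gluing by the identity gives the standard sphere. Our gluing map is supported in the disc $D^q\times D^k$, and changing a gluing map on a disc changes the result by connected sum with the corresponding twisted sphere. Thus $M$ is diffeomorphic to $\gamma(\varphi_*\alpha)$.

Choose a smooth function $\theta\colon[0,\infty)\to[0,1]$ that is $0$ on $[0,1]$, is $1$ on $[2,\infty)$, and satisfies $|\theta'|\leq2$. Define
$$
\Gamma(u,v)=\bigl(u,\,v+R_u(v)\bigr),\qquad R_u(v)=\theta\!\left(\frac{|u|}{|v|}\right)\bigl(g_u(v)-v\bigr),
$$
where $R_u(v)=0$ if $u=0$ or $v=0$. Then $\Gamma$ is continuous and homogeneous of degree one. Since $\theta'$ vanishes outside $[1,2]$, on each cone of $L$ we have
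$$
\|DR_u(v)\|\leq\delta+\left|\theta'\!\left(\frac{|u|}{|v|}\right)\right|\frac{|u|}{|v|^2}\,\delta|v|\leq5\delta=\frac12.
$$
Hence $R_u$ is a $\frac12$-Lipschitz map of $\R^{k+1}$, and $v\mapsto v+R_u(v)$ is a homeomorphism fixing the origin. It follows that $\Gamma$ is a continuous bijection of the complement of the origin.

Take a $(q+1)$-simplex $A\subset\R^{q+1}$ with the origin in its interior. The join $K=\partial A\ast L$ in $\R^{q+1}\times\R^{k+1}$ meets every ray exactly once. So
$$
t\colon|K|\longrightarrow M,\qquad t(u,v)=[\Gamma(u,v)],
$$
is a continuous bijection of compact Hausdorff spaces, and thus a homeomorphism.

It remains to check that $t$ is a smooth immersion on each facet of $K$. We use the fact that a map homogeneous of degree one with invertible derivative induces an immersion on rays.

Near a point of the facet with $v\neq0$, we use $\kappa_1$. There $\Gamma$ is smooth on the cone over the facet; this includes the points with $u=0$, near which $\Gamma$ is the identity. Its derivative is block triangular with diagonal blocks $I$ and $I+DR_u$, so it is invertible.

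Near a point with $v=0$ we have $|u|>2|v|$, so $\Gamma(u,v)=(u,g_u(v))$ and
$$
\kappa_2\,t(u,v)=\bigl(u,\Phi_u(v)\bigr)/|u|.
$$
On the cone over the facet, $\Phi_u$ is an invertible linear map depending smoothly on $u$. So $(u,v)\mapsto(u,\Phi_u(v))$ is again smooth with invertible derivative.
\end{proof}

Next we show that one compact family accounts for almost all of the spheres $E_{p,s}$.

\begin{lemma}\label{LFamily}
For each prime $p\geq5$ there are a $k\geq6$, a finite pointed complex $X$, and a pointed map $\varphi\colon X\to\Diff(D^k)$ such that $E_{p,s}$ lies in the image of $\gamma\circ\varphi_*$ for all sufficiently large $s$.
\end{lemma}

\begin{proof}
The spectrum $\Sigma^{2e-2p}V(1)$ has its cells in dimensions $2e-2p$ to $2e$, and $e\geq4p+2$. By the Freudenthal suspension theorem it is the suspension spectrum of a simply connected finite complex $Y$, and $v_2$ is represented by a map of spaces $w\colon\Sigma^eY\to Y$. Write $w^r\colon\Sigma^{re}Y\to Y$ for the $r$-th iterate of $w$, and
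$$
a_r\colon S^{(r+2)e-2p}\longrightarrow Y
$$
for its restriction to the bottom cell.

The composite of $v_2^2$ with the projection to the top cell is a stable map from $Y$ to $S^0$. Its adjoint maps $Y$ to the basepoint component of $\Omega^\infty\Sigma^\infty S^0$, which is homotopy equivalent to the identity component of $G$. We obtain a map $f\colon Y\to G$, and $f\circ a_r=\pm\beta_{r+2}$ by Proposition~\ref{PSmith}.

The reduced homology of $Y$ is $p$-torsion, so by Sullivan's theorem
$$
[Y,G/PL]\cong[Y,G/PL[\tfrac12]]\cong\widetilde{KO}(Y)[\tfrac12].
$$
The last group is a summand of $\widetilde K(Y)[\frac12]=0$. Hence the composite of $f$ with $G\to G/O$ lifts to a map $Y\to PL/O$. Since $Y$ is finite, the lift factors up to homotopy through a map $f'\colon Y\to PL_k/O_k$ for some $k\geq6$. By Section~\ref{SSpheres}, the class $f'\circ a_r$ stabilizes to $\pm E_{p,r+2}$ in $\pi_*(PL/O)$.

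Choose $b$ with $be>k+1$, and put $X=\Sigma^{be-k-1}Y$. Let $\varphi$ be the map $X\to\Omega^{k+1}(PL_k/O_k)\simeq\Diff(D^k)$ adjoint to
$$
\Sigma^{k+1}X=\Sigma^{be}Y\stackrel{w^b}{\longrightarrow}Y\stackrel{f'}{\longrightarrow}PL_k/O_k.
$$
For $s\geq b+2$, let $\alpha=\Sigma^{be-k-1}a_{s-b-2}\in\pi_*(X)$. The adjoint of $\varphi\circ\alpha$ is, up to sign,
$$
f'\circ w^b\circ\Sigma^{be}a_{s-b-2}=f'\circ a_{s-2}.
$$
Thus $\gamma(\varphi_*\alpha)=\pm E_{p,s}$ by Proposition~\ref{PMorlet}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TMain}$(i)$]
Take $\varphi$ from Lemma~\ref{LFamily}, and let $\ell$ be the number of vertices of the complex $L$ that Lemma~\ref{LJoin} assigns to it. For large $s$, the sphere $E_{p,s}$ of dimension $d$ is smoothly triangulated by $\partial\Delta^{q+1}\ast L$ with $q=d-k-1$. This complex has
$$
q+2+\ell=d+(\ell-k+1)
$$
vertices, and $\ell-k+1$ depends only on $p$. The finitely many remaining values of $s$ are covered by increasing the constant.
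\end{proof}

For part~$(ii)$ we combine Proposition~\ref{PEmbed} with the classical relation between embeddings of homotopy spheres and desuspension, as in~\cite{HLS,Levine}.

\begin{proof}[Proof of Theorem~\ref{TMain}$(ii)$]
Let $E=E_{p,1}$, of dimension $d=2p(p-1)-2$, and suppose that $\vx(E)\leq d+p$. By Proposition~\ref{PEmbed}, $E$ embeds smoothly in $S^{d+k}$ with $k=p-2\geq3$. Its normal bundle is classified by an element $\nu\in\pi_{d-1}(SO(k))$.

Write $k=2l+1$. Since $p\geq2l$, a theorem of Serre~\cite{Serre} shows that $Spin(2l+1)$ is $p$-locally equivalent to $S^3\times S^7\times\cdots\times S^{4l-1}$. For $1\leq i\leq l$, the group $\pi_{d-1}(S^{4i-1})$ lies in the stem $j=d-4i$. We have $j\equiv-2-4i\pmod{2p-2}$ and $4\leq4i\leq2p-6$, so $j\not\equiv-1,-2\pmod{2p-2}$. By Proposition~\ref{PToda}$(i)$, $\nu$ has finite order $r$ prime to $p$.

The ambient connected sum of $r$ copies of the embedded sphere has normal bundle $r\nu=0$. Choose a framing of this bundle. The Pontryagin--Thom construction gives an element of $\pi_{d+k}(S^k)$. It stabilizes to $\pm r\beta_1\neq0$, because the stable framing of a homotopy $d$-sphere is unique. This contradicts Proposition~\ref{PToda}$(ii)$.
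\end{proof}

\section{Proof of Theorem~\ref{TPlanes}}

The calculation below uses Massey's description of the cohomology of a normal sphere bundle~\cite{Massey}. Kramer~\cite{Kramer} used characteristic classes in a similar way to study smooth projective planes in incidence geometry.

\begin{lemma}\label{LPontryagin}
Let $m\in\{4,8\}$, and let $M$ be a closed smooth $2m$-manifold with $H^*(M;\Z)=\Z[x]/(x^3)$, where $x$ has degree $m$. If $M$ embeds smoothly in $S^{3m+1}$, then $p_1(M)=\pm2x$ when $m=4$, and $p_2(M)=\pm6x$ when $m=8$.
\end{lemma}

\begin{proof}
Let $\nu$ be the normal bundle, which has rank $m+1$. Let $F$ be the boundary of a tubular neighbourhood of $M$, and let $N$ be the closure of the complement of this neighbourhood. By Alexander duality, $H^m(N)\cong\Z$ and $H^{3m}(N)=0$. Let $y\in H^m(F)$ be the restriction of a generator of $H^m(N)$, so that $y^3=0$.

The Mayer--Vietoris sequence shows that $x$ and $y$ form a basis of $H^m(F)$. Since $H^{m+1}(M)=0$, the Gysin sequence then shows that $y$ restricts to a generator on each fibre $S^m$ of $F\to M$. So $H^*(F)$ is free over $H^*(M)$ on $1$ and $y$. Write $y^2=axy+bx^2$ with $a,b\in\Z$. Then
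$$
0=y^3=(a^2+b)x^2y,
$$
and hence $b=-a^2$.

Let $T$ be the tangent bundle along the fibres of $F\to M$. For a suitable orientation its Euler class is $2y+cx$ with $c\in\Z$. The pullback of $\nu$ to $F$ is $T\oplus\R$, and the top Pontryagin class of $T$ is the square of its Euler class. Thus, in $H^{2m}(F)$,
$$
p_{m/2}(\nu)=(2y+cx)^2=4(a+c)xy+(c^2-4a^2)x^2.
$$
The left side comes from $M$, so $c=-a$ and $p_{m/2}(\nu)=-3a^2x^2$.

Write $p(M)=1+\lambda x+\mu x^2$ with $\lambda,\mu\in\Z$. Then $p(\nu)=1-\lambda x+(\lambda^2-\mu)x^2$, which gives
$$
\mu=\lambda^2+3a^2.
$$
Orient $M$ so that $\langle x^2,[M]\rangle=1$, and apply Hirzebruch's signature theorem.

If $m=4$, it reads $7\mu-\lambda^2=45$, that is, $2\lambda^2+7a^2=15$. This forces $a^2=1$ and $\lambda^2=4$.

If $m=8$, it reads $381\mu-19\lambda^2=14175$, that is,
$$
362\lambda^2+1143a^2=14175.
$$
So $a$ is odd and $a^2\leq12$. The case $a^2=9$ gives $362\lambda^2=3888$, which has no integer solution. Hence $a^2=1$ and $\lambda^2=36$.
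\end{proof}

\begin{proof}[Proof of Theorem~\ref{TPlanes}]
Take a smooth triangulation of $M$ with $n\leq\frac{3d}{2}+3$ vertices. By~\cite{BK87}, we have $d=2m$ and $n=3m+3$ with $m\in\{1,2,4,8\}$, and $M$ is like a projective plane. If $m=1$, then $M$ is $\R P^2$. If $m=2$, the triangulation is K\"uhnel's $9$-vertex triangulation of $\mathbb CP^2$~\cite{BK87,KL}. PL homeomorphic smooth $4$-manifolds are diffeomorphic~\cite{HM}, so $M$ is $\mathbb CP^2$.

Let $m\in\{4,8\}$. Then $M$ is simply connected and $H^*(M;\Z)=\Z[x]/(x^3)$. By Proposition~\ref{PEmbed}, $M$ embeds smoothly in $S^{n-2}=S^{3m+1}$. With the orientation of signature $1$, Lemma~\ref{LPontryagin} gives $p_1^2[M]=4$ when $m=4$, and $p_2^2[M]=36$ when $m=8$. These are the values for $\mathbb HP^2$ and $\mathbb OP^2$~\cite{BH}. Kramer and Stolz~\cite{KS} proved that, for $m=4,8$, a closed simply connected smooth $2m$-manifold with this cohomology is determined up to diffeomorphism by the Pontryagin number $p_{m/4}^2$. The theorem follows.
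\end{proof}

\end{document}
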